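\documentclass[a4paper,12pt]{article}

\title{Representation stability for canonical divisors\\ and Schanuel's theorem below the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Mthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\Hom}{Hom}
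\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\maketitle

\begin{abstract}
We count rational functions of degree $d$ on a curve of genus $g$ over a fixed large finite field, uniformly in the curve. The Riemann hypothesis gives the expected asymptotic formula only for $d>g$. We prove it, with a power saving, for $(\frac{27}{28}+\varepsilon)g\le d\le g$ on every curve of large genus that is not a cover of small degree of a curve of small genus. On Petri curves we reach the Brill--Noether threshold $(\frac12+\varepsilon)g$. The main ingredient is a restriction on the representations of the symmetric group that occur in the top \'etale cohomology of the variety of ordered canonical divisors. It holds even when that variety is singular in small codimension.
\end{abstract}

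\section{Introduction}\label{sec:intro}

Let $C/\Fb_q$ be a smooth, projective, geometrically connected curve of genus $g\ge2$, and let $\Hom_d(C,\Pb^1)$ be the scheme of morphisms of degree $d\ge1$ from $C$ to $\Pb^1$. Its $\Fb_q$-points are the points of height $q^d$ on the projective line over $\Fb_q(C)$. The function field form of Schanuel's theorem \cite{Sch}, due to DiPippo \cite{DiP} and Wan \cite{Wan}, says that the two numbers
\[
F_d:=\#\Hom_d(C,\Pb^1)(\Fb_q),\qquad
M_d:=\frac{\#\Pic^0(C)(\Fb_q)}{(q-1)\,\zeta_C(2)}\;q^{2d+2-2g}
\]
are asymptotic when $C$ is fixed and $d\to\infty$.

We let the curve vary, and ask how large $d$ has to be in terms of $g$.

Since $M_d$ is roughly $q^{2d+1-g}$, one cannot hope to go below $d=g/2$. The Riemann--Roch theorem handles $d\ge 2g-1$. The Riemann hypothesis for the unramified $L$-functions of $C$ gives an error term $c^{\,g}q^{d+1}$ for $d\le 2g$, with $c$ absolute. This is smaller than $M_d$ only when $d>g$, however large $q$ is. The purpose of this paper is to cross this barrier.

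For $d\le g$ the polar divisor of a function is special, so the problem is one about subdivisors of canonical divisors. Put $N=2g-2$ and $r=g-1=\dim|K|$, and define
\[
X:=\{(x_1,\dots,x_N)\in C^N:\textstyle\sum x_i\sim K\},\qquad
I_e:=\{(D,D')\in C^{(e)}\times C^{(N-e)}: D+D'\sim K\}.
\]
Both are finite and flat over $|K|$, and the symmetric group $S_N$ acts on $X$.

\paragraph{Notations:} We write $K$ for the canonical bundle and $C^{(e)}$ for the $e$-th symmetric power. Cohomology is taken over an algebraically closed field $k$, with coefficients in $\Lambda=\overline{\mathbb Q}_\ell$ for a prime $\ell\ne\operatorname{char}k$. We put
\[
t(n):=\max\{h^0(D)-1: D \text{ a divisor on } C_k,\ \deg D\le n\}.
\]
This does not change when $k$ is enlarged. We call $C$ a \emph{Petri curve} if $H^0(A)\otimes H^0(K-A)\to H^0(K)$ is injective for every line bundle $A$ on $C_k$. The general curve is Petri \cite{Gie}.

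\begin{Mthm}[Representation stability]\label{thm:main}
Let $C$ be a smooth projective connected curve of genus $g\geq 2$ over an algebraically closed field of any characteristic. Let $m,h\ge1$ be integers with $2m\le N$ and $t(2m)\le h$. If $i<m-2h$, then $H^{2r-i}(X)$ contains no irreducible representation of $S_N$ whose Young diagram has a second row of length at least $m$.
\end{Mthm}

For Petri curves a classical argument gives more.

\begin{thm}\label{thm:petri}
Let $C$ be a Petri curve and $0\le e\le N$. Then $I_e$ is smooth of dimension $r$, and
\[
H^i(I_e)\cong\bigoplus_{a\ge0}H^{i-2a}(C^{(e)})(-a)\qquad\text{for } i<r-1-t(e).
\]
The isomorphism can be chosen Galois equivariant over any field of definition over which $C$ has a point.
\end{thm}

Combined with an exponential bound for the Betti numbers of $\Hom_d(C,\Pb^1)$, these two theorems give the following counts.

\begin{thm}\label{thm:count}
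Let $C/\Fb_q$ have genus $g\geq 2$, and let $m,h\ge1$ satisfy $t(2m)\le h$. For $m\le d\le 2g-1-m$,
\[
|F_d-M_d|\le 8\cdot4^{6g+10d}\;q^{\,d+1-(m/2-h)}.
\]
\end{thm}

\begin{thm}\label{thm:petricount}
Let $C/\Fb_q$ be a Petri curve of genus $g\geq 2$. For $1\le d\le g$,
\[
|F_d-M_d|\le 8\cdot4^{6g+10d}\;q^{\,d+2-(g-t(d))/2}.
\]
\end{thm}

\begin{cor}[Schanuel's theorem below the genus]\label{cor:main}
Let $0<\varepsilon<\frac12$ and $q\ge2^{136/\varepsilon}$. Let $C/\Fb_q$ have genus $g\ge g_0(\varepsilon)$, and suppose that we are in one of the following cases:
\begin{enumerate}[(i)]
\item $\theta=\frac{27}{28}$, and $C_{\overline{\Fb}_q}$ has no finite map of degree at most $6$ to a smooth curve of genus at most $g/4$;
\item $\theta=\frac34$, and $t(g)\le\varepsilon g/8$;
\item $\theta=\frac12$, and $C$ is a Petri curve.
\end{enumerate}
Then for $(\theta+\varepsilon)g\le d\le g$ we have
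\[
\left|\frac{F_d}{M_d}-1\right|\le q^{-\varepsilon g/2}.
\]
\end{cor}

There is no condition on the characteristic, and $q$ may be prime. Case (i) includes every curve whose Jacobian is geometrically simple and whose geometric gonality is at least $7$.

\begin{rmk}
Some hypothesis on covers is needed: a hyperelliptic curve has no function of odd degree $d\le g$. The constant $\frac12$ in (iii) is optimal, because a Petri curve has no nonconstant function of degree at most $g/2$. We do not claim that the constants in (i) and (ii) are optimal, and we obtain no asymptotic formula for small $q$.
\end{rmk}

\subsection*{Methods}

Riemann--Roch and inclusion--exclusion over base points express $F_d-M_d$ through the differences $\#I_e-\#I_{e-1}$. These are traces of Frobenius on the parts of $H^*(X)$ indexed by diagrams with two rows. The usual way to bound such traces is to combine a Lefschetz theorem with Poincar\'e duality away from the singular locus, as we do for Petri curves. In general this fails. A single pencil of degree $n$ makes $X$ singular in codimension less than $2n$, and we need a range of degrees that is linear in $g$.

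Instead we group $2m$ of the zeros of a differential into pairs, and study the part of the cohomology that is odd in each pair. We stratify according to how the $i$-th pair meets a generic point $P_i$. If few pairs equal $2P_i$, Artin's vanishing theorem applies. If many do, we show that the local cohomology vanishes unless the differential has many further multiple zeros. This local statement is the heart of the paper. From nonzero local cohomology we extract an approximate rational function, defined over a valuation ring, with a pole near each of these $P_i$. Hensel's lemma then bounds the number of generic poles that such a function can have.

\paragraph{Context and connection to other works.}
\begin{itemize}
\item \textit{Counting in large genus:} Estimates for $F_d$ that are uniform in the curve were used by Elkies \cite{Elk} to construct nonlinear codes, and by Thunder and Widmer \cite{TW} to count points of fixed degree. They rest on Riemann--Roch and Clifford's theorem, on the Riemann hypothesis, or on an average over the Jacobian. The weaker question of whether some $F_d$ is positive is that of bounding the gonality; see \cite{CT,FGH}. Our concern here is the asymptotic formula. Its topological counterpart, Segal's theorem \cite{Seg}, requires $d>2g$.

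\item \textit{Cohomological methods:} Deducing counts over a fixed field from a linear stable range and exponential Betti bounds follows Ellenberg, Venkatesh and Westerland \cite{EVW}. Shende and Tsimerman \cite{ST} applied this strategy to theta loci of hyperelliptic curves. The link between $S_N$-representations and factorization statistics is developed in \cite{CEF}, and Sawin \cite{Saw} exploited it for varieties of ordered roots with small singular locus. Our Betti bound uses a presentation by equations of low degree, a device also used by Gou, Wang and Xu \cite{GWX}, who credit it to Sawin and Shusterman. Theorem~\ref{thm:petri} is a Lefschetz theorem of the kind proved by Fulton--Lazarsfeld \cite{FL} and Debarre \cite{Deb}. Obtaining vanishing from affineness and nontrivial local monodromy is familiar from Esnault--Viehweg \cite{EV}.
\end{itemize}

\subsection*{Outline of the paper}
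\begin{itemize}
\item Section~\ref{sec:prelim} collects the results that we quote.
\item Section~\ref{sec:local} proves the local vanishing statement, Proposition~\ref{prop:local}.
\item Section~\ref{sec:coho} proves Theorem~\ref{thm:petri} and Main Theorem~\ref{thm:main}.
\item Section~\ref{sec:count} bounds the Betti numbers and derives the counts.
\end{itemize}

\subsection*{Further results}

\textit{Irreducibility.} Applied over the extensions of $\Fb_q$, the count has a geometric consequence. The proof closes Section~\ref{sec:count}.

\begin{cor}\label{cor:irred}
In Theorem~\ref{thm:count}, suppose that $d>g-(m/2-h)$. Then $\Hom_d(C,\Pb^1)$ is geometrically irreducible of dimension $2d+1-g$.
\end{cor}

\section{Preliminaries}\label{sec:prelim}

Schemes are separated and of finite type over an algebraically closed field unless stated otherwise. Complexes are bounded and constructible, and functors are derived. Recall that $\Gc\in\pD^{\le a}$ means $\dim\operatorname{supp}\mathcal H^j(\Gc)\le a-j$ for all $j$. In particular, a sheaf on a scheme of dimension $r$ lies in $\pD^{\le r}$.

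\begin{lem}\label{lem:perv}
Let $\Gc\in\pD^{\le a}(Y)$.
\begin{enumerate}[(1)]
\item If $\iota\colon S\to Y$ is an immersion and $S$ is locally cut out by $c$ equations, then $\iota^!\Gc\in\pD^{\le a+c}(S)$.
\item If $Y$ is proper over an affine scheme, with fibres of dimension at most $f$, then $H^n(Y,\Gc)=0$ for $n>a+f$.
\item If $\dim\operatorname{supp}\Gc\le\delta$, then $H^n(Y,\Gc)=0$ for $n>a+\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Direct image under an affine morphism preserves $\pD^{\le a}$ \cite[4.1.1]{BBD}. This and the localization triangle give (1) for $c=1$, and hence for all $c$. A proper direct image raises the bound $a$ by at most $f$ \cite[4.2.4]{BBD}, which gives (2). For (3), the group $H^i(Y,\mathcal H^j\Gc)$ vanishes unless $i\le2\min(\delta,a-j)\le\delta+a-j$.
\end{proof}

The \emph{costalk} of $\Gc$ at a closed point $y$ is $\iota_y^!\Gc$, where $\iota_y$ is the inclusion of $y$. It is dual to the stalk of the Verdier dual. Hence costalks are unchanged by \'etale pullback, and a complex whose costalks all vanish is zero. Moreover, if $p$ is proper and $p_*\Gc$ has a nonzero costalk at $z$, then $\Gc$ has a nonzero costalk at some closed point over $z$.

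\begin{defn}
The direct image of $\Lambda$ under $C^2\to C^{(2)}$ splits as $\Lambda\oplus\Sc$, where exchanging the factors acts on $\Sc$ by $-1$. We call $\Sc$ the \emph{sign sheaf}. On a scheme with maps $B_i$ to $C^{(2)}$ for $i\in I$, we write $\Sc_I=\bigotimes_{i\in I}B_i^*\Sc$.
\end{defn}

We need two further results from the literature.

\begin{thm}[{Katz \cite[Theorem 12]{Katz}}]\label{thm:katz}
If $W\subset\Ab^n$ is defined over $\overline{\Fb}_q$ by $c$ equations of degree at most $\delta$, then $\sum_i\dim H^i_c(W)\le3(\delta+2)^{n+c}$.
\end{thm}

\begin{thm}[Castelnuovo; see \cite{Rat} for positive characteristic]\label{thm:cast}
A nondegenerate integral curve of degree $n$ in $\Pb^s$, $s\ge2$, has geometric genus at most $\sum_{i\ge1}\max(0,\,n-1-i(s-1))$.
\end{thm}

\begin{lem}\label{lem:cast}
Let $g\ge42$ and $w=\lfloor g/42\rfloor$. If $C_k$ has no finite map of degree at most $6$ to a smooth curve of genus at most $g/4$, then $t(14w)\le2w$.
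\end{lem}

\begin{proof}
Otherwise $C_k$ maps, with some degree $\mu$, onto a nondegenerate curve of degree at most $14w/\mu$ in $\Pb^s$, where $s\ge2w+1$. Such a curve has degree at least $s$, so $\mu\le6$. If $\mu=1$, Theorem~\ref{thm:cast} gives $g<2w(6+5+\dots+1)=42w$, which is false. If $\mu\ge2$, it shows that the image has geometric genus less than $5w+3w+w\le g/4$, contrary to the hypothesis.
\end{proof}

Finally, a \emph{power sum with $B$ terms} is a sequence $a_j=\sum_{i=1}^B\pm\alpha_i^j$ with $\alpha_i\in\mathbb C$.

\begin{lem}\label{lem:power}
If a power sum with $B$ terms satisfies $a_j=O(\rho^j)$, then $|a_1|\le B\rho$.
\end{lem}

\begin{proof}
The rational function $\sum_ja_jx^j$ has no pole in $|x|<1/\rho$. So the terms with $|\alpha_i|>\rho$ cancel.
\end{proof}

\section{Local cohomology at generic double zeros}\label{sec:local}

Let $C$ be defined over the algebraically closed field $k$, and let $2m\le N$. Choose an algebraically closed extension $\Omega/k$ and points $P_1,\dots,P_m\in C(\Omega)$ such that $(P_1,\dots,P_m)$ lies over the generic point of $C^m$. In this section we work over $\Omega$, and we put $V=H^0(C_\Omega,K)$. Let
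\[
Y:=\Big\{([\omega],B_1,\dots,B_m,x_{2m+1},\dots,x_N):\ B_i\in C^{(2)},\ \ \textstyle\sum B_i+\sum x_a=\dv\omega\Big\},
\]
and let $\Fc=\Sc_{\{1,\dots,m\}}$ on $Y$.

\begin{prop}\label{prop:local}
Let $y$ be a closed point of $Y$, with canonical divisor $D=\dv\omega$. Suppose that $B_i=2P_i$ for all $i$ in a nonempty set $J$. If $\Fc$ has a nonzero costalk at $y$, then
\[
|J|\le h^0\big(2(D-D_{\mathrm{red}})\big)-2.
\]
\end{prop}

The proof has two steps. We first turn a nonzero costalk into an approximate linear relation, and then we correct that relation to an exact one. Throughout, $O=\Omega[[\pi]]$, its fraction field is $E$, and $V_O=V\otimes_\Omega O$.

\subsection{From costalks to approximate relations}

\begin{defn}
A \emph{linear family} consists of a reduced scheme $T$, a dense open subset $u\colon T^\circ\to T$, a relative divisor $R\subset C\times T$ which is a sum of sections, and a subbundle $\Vc\subset V\otimes\Oc_T$ with $\Vc_s\subset H^0(K-R_s)$ for all $s\in T$. For $I\subset\{1,\dots,m\}$ put
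\[
Y(T,I):=\Big\{(s,[\omega],(B_i)_{i\in I}):\ [\omega]\in\Pb(\Vc_s),\ \ R_s+\textstyle\sum B_i\le\dv\omega\Big\}.
\]
It carries the sheaf $u_!\Lambda\otimes\Sc_I$, where the first factor is pulled back from $T$. A closed point of $Y(T,I)$ is \emph{critical} if this sheaf has a nonzero costalk there and, for every $i\in I$, we have $B_i=2P_i$ and $\dv\omega-R_s$ has multiplicity exactly $2$ at $P_i$.
\end{defn}

Elements of $\Vc$ are always evaluated as sections of $K(-R)$, in some local trivialization. The first lemma lets us mark more zeros while keeping a vector bundle of differentials.

\begin{lem}\label{lem:mark}
Let $T$ be a linear family and $A$ a finite set. Let
\[
Z:=\Big\{(s,(x_a)_{a\in A},[\omega],(B_i)_{i\in I}):\ [\omega]\in\Pb(\Vc_s),\ \ R_s+\textstyle\sum x_a+\sum B_i\le\dv\omega\Big\}.
\]
Suppose that $u_!\Lambda\otimes\Sc_I$ has a nonzero costalk at $z\in Z$. Then there is a linear family $(T',T'^\circ,R',\Vc')$ over $T\times C^A$ with the following properties:
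\begin{enumerate}[(1)]
\item $T'^\circ$ maps to $T^\circ\times C^A$, and $R'=R+\sum x_a$;
\item $\Vc'\subset\Vc$, and over $T'^\circ$ the fibres of $\Vc'$ consist of all elements of $\Vc$ that vanish on $R'$;
\item the sheaf of $Y(T',I)$ has a nonzero costalk at some closed point over $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Stratify $T^\circ\times C^A$ by the dimension of $\Vc_s\cap H^0(K-R_s-\sum x_a)$. The sheaf on $Z$ is an iterated extension of its restrictions to the preimages of the strata, extended by zero. One of these has a nonzero costalk at $z$. Call the corresponding reduced stratum $T'^\circ$.

The intersections above define a map from $T'^\circ$ to a Grassmannian $\mathrm{Gr}(V)$. Let $T'$ be the closure of its graph in $T\times C^A\times\mathrm{Gr}(V)$, and let $\Vc'$ be the tautological bundle. The conditions $\Vc'\subset\Vc$ and $\Vc'\subset H^0(K-R')$ are closed, so (1) and (2) hold.

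The map $Y(T',I)\to Z$ is proper, and over the stratum it is an isomorphism of reduced schemes. So it pushes the sheaf of $Y(T',I)$ forward to the chosen extension by zero. This gives (3).
\end{proof}

\begin{lem}\label{lem:approx}
Suppose that $Y(T,I)$ has a critical point over $s\in T$. Then there are $\gamma\in T(O)$, with closed point $s$ and generic point in $T^\circ$, and points $x_i\in C(O)$ reducing to $P_i$ for $i\in I$, such that the following holds for every $i\in I$:
\begin{equation}\label{eq:star}
\eta\in\Vc_\gamma\ \text{ and }\ \eta(x_j)=0\text{ for all }j\in I\setminus\{i\}\quad\Longrightarrow\quad\eta(x_i)\in\pi O.
\end{equation}
\end{lem}

\begin{proof}
We induct on $|I|$. If $I$ is empty, then $\gamma$ exists because $T^\circ$ is dense. So let $I$ be nonempty, and let $y=(s,[\omega],(2P_i))$ be the critical point.

We claim that the functionals $\eta\mapsto\eta(P_i)$, $i\in I$, are linearly dependent on $\Vc_s$. Suppose not. Let $\widetilde Y\to Y(T,I)$ be the finite cover that orders each pair as $B_i=x_i+x_i'$. It has a single point $\tilde y$ over $y$. Take a local coordinate at each $P_i$, and let $z_i,z_i'$ be the coordinates of $x_i,x_i'$. Near $\tilde y$, the scheme $\widetilde Y$ is cut out in $\Pb(\Vc)\times(C^2)^I$ by the equations
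\[
\eta(z_i)=0,\qquad\frac{\eta(z_i)-\eta(z_i')}{z_i-z_i'}=0\qquad(i\in I).
\]
At $P_i$ we have $\omega=c_iz^2+\cdots$ with $c_i\ne0$. So on the fibre over $s$ the differentials of these equations are
\[
\dot\eta(P_i),\qquad\frac{d\dot\eta}{dz}(P_i)+c_i(\dot z_i+\dot z_i'),
\]
where $\dot\eta\in\Vc_s/\langle\omega\rangle$. They are independent, so $\widetilde Y\to T$ is smooth at $\tilde y$.

The costalk of the pullback of $u_!\Lambda$ at $\tilde y$ is therefore canonically a shift and twist of $\iota_s^!u_!\Lambda$. In particular, every $T$-automorphism that fixes $\tilde y$ acts trivially on it. But the costalk of $u_!\Lambda\otimes\Sc_I$ at $y$ is the part on which each exchange $x_i\leftrightarrow x_i'$ acts by $-1$. It is therefore zero, a contradiction. This proves the claim.

Choose a nonzero relation among the functionals. Let $A\subset I$ be its support, and put $I'=I\setminus A$. Now order only the pairs with $i\in A$. The sheaf of $Y(T,I)$ is a direct summand of the direct image of $u_!\Lambda\otimes\Sc_{I'}$ from this cover, so the latter has a nonzero costalk at the point over $y$. Forgetting the points $x_i'$ maps the cover to the scheme $Z$ of Lemma~\ref{lem:mark}, formed with $A$ and $I'$. This map is \'etale at our point, since for $i\in A$ the residual divisor has multiplicity one at $P_i$.

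Lemma~\ref{lem:mark} thus gives a critical point of some $Y(T',I')$. By induction we obtain $\gamma'\in T'(O)$ and points $x_i$ for $i\in I'$. The image of $\gamma'$ in $T\times C^A$ supplies $\gamma$ and the points $x_i$ for $i\in A$.

It remains to check \eqref{eq:star}. For $i\in A$, apply the chosen relation to the reduction of $\eta$ modulo $\pi$. For $i\in I'$, the section $\eta$ vanishes on $R'_{\gamma'}$. The generic point of $\gamma'$ lies in $T'^\circ$ and $\Vc'_{\gamma'}$ is saturated in $V_O$, so $\eta\in\Vc'_{\gamma'}$. The divisors $R_\gamma$ and $R'_{\gamma'}$ agree near $P_j$ for $j\in I'$, so the inductive hypothesis gives $\eta(x_i)\in\pi O$.
\end{proof}

\subsection{From approximate relations to exact ones}

By the residue theorem, the polar part of a rational function is a functional on jets of differentials that kills $V$. The next lemma bounds the number of generic poles of a functional that kills $V$ only approximately. Its first step, replacing the functional by a congruent one with as few poles as possible, is a non-archimedean analogue of the approximation of Hankel forms in \cite{AAK}.

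Let $S$ be a relative effective divisor on $C_O$, with reduction $\overline S$. Then $H^0(K|_S)$ is a direct sum of local parts indexed by the points of $\overline S$.

\begin{lem}\label{lem:hensel}
Let $\varphi\colon H^0(K|_S)\to E/\pi O$ be a nonzero $O$-linear map that vanishes on the image of $V_O$. Let $\Pi\subset C(\Omega)$ be the set of points at which its local part is nonzero. Then
\[
\operatorname{trdeg}_kk(\Pi)\le h^0(2\overline S)-2.
\]
\end{lem}

\begin{proof}
\textit{Step 1: a minimal polar part.} Fix $P\in\Pi$ and a local parameter $z$ at $P$, and trivialize $K$ by $dz$. The local part $\varphi_P$ is then a functional on $O[[z]]$. Let $\mathfrak a$ be the largest ideal that it kills. This is a proper ideal which contains the equation of $S$. So its image in $\Omega[[z]]$ is $(z^\kappa)$, where $1\le\kappa=\kappa_P\le\operatorname{mult}_P\overline S$.

By Weierstrass preparation, $\mathfrak a$ contains a monic polynomial $b\equiv z^\kappa\pmod\pi$ of degree $\kappa$. The algebra $\Ac=O[[z]]/(b)$ is free over $O$, and the image of $\mathfrak a$ lies in $\pi\Ac$.

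Write $\Res$ for the sum of the residues at the poles that reduce to $P$. Equivalently, it is the coefficient of $z^{-1}$ after expanding in the $\pi$-adic completion of $O((z))$, with $\pi$ inverted. The pairing $\Res(f_1f_2/b)$ on $\Ac$ is perfect. So there is $a\in E[z]$ with
\[
\varphi_P(f)\equiv\Res(af/b)\pmod{\pi O}.
\]
If $f\in\Ac$ and $af\in\pi\Ac$, then $f$ lies in the image of $\mathfrak a$, and so $f\in\pi\Ac$. Hence multiplication by $a$ is injective on $\Ac\otimes E$, and $a$ has an inverse $\alpha$ there. Moreover $\alpha\in\Ac$. Otherwise $f=\pi^n\alpha$ would lie in $\Ac\setminus\pi\Ac$ for some $n\ge1$, although $af=\pi^n$. We may therefore write
\[
\alpha a+\beta b=1,\qquad\alpha\in O[z],\quad\beta\in E[z].
\]

\textit{Step 2: a deformation.} For $v\in\pi O[z]$ of degree less than $2\kappa$, put
\[
p_v:=\frac{a-\beta v}{b+\alpha v}=\frac ab-\frac{v}{b(b+\alpha v)}.
\]
Its numerator and denominator are coprime, since $\alpha(a-\beta v)+\beta(b+\alpha v)=1$. So $p_v$ has exactly $\kappa$ poles reducing to $P$, counted with multiplicity. For $f\in O[[z]]$ we have
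\[
\Res(p_vf)=\Res(af/b)+\sum_{n\ge1}(-1)^n\Res\big(\alpha^{n-1}v^nf/b^{n+1}\big).
\]
The sum is a power series over $O$ in the coefficients of $v$. Its linear part reduces modulo $\pi$ to $-\Res(vf/z^{2\kappa})$, which is a perfect pairing on $\Omega[z]/(z^{2\kappa})$.

\textit{Step 3: an exact solution.} Put $S_0=\sum_{P\in\Pi}\kappa_PP\le\overline S$ and $\sigma=\deg S_0$. By Riemann--Roch, the map $V\to H^0(K|_{2S_0})$ has rank
\[
c=2\sigma+1-h^0(2S_0).
\]
Choose differentials $\eta_1,\dots,\eta_c$, \emph{defined over $k$}, whose images are independent. Consider the equations
\[
\sum_{P\in\Pi}\Res(p_{v_P}\eta_j)=0\qquad(1\le j\le c)
\]
in the $2\sigma$ coefficients of the polynomials $v_P$. Their constant terms lie in $\pi O$, because $\varphi(\eta_j)=0$. Their linear parts are independent modulo $\pi$. By Hensel's lemma they have a solution in $\pi O$.

We obtain a divisor $S'\in C^{(\sigma)}(O)$ reducing to $S_0$. We also obtain a polar part $p$ on $C_E$, with polar divisor exactly $S'_E$, whose residue pairing with each $\eta_j$ is zero.

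\textit{Step 4: counting parameters.} Let $\mathbb S$ be the $k$-variety of pairs $(G,p)$, where $G\in C^{(\sigma)}$ and $p$ generates $\Oc(G)/\Oc$. It is open in a vector bundle over $C^{(\sigma)}$, and is smooth of dimension $2\sigma$. Let $\mathbb S'\subset\mathbb S$ be the $k$-subscheme on which $p$ pairs to zero with $\eta_1,\dots,\eta_c$.

Write our polar part locally as $a'/b'$ with $a',b'$ coprime. Its first order variations $(b'\dot a'-a'\dot b')/b'^2$ fill out $H^0(\Oc(2S'_E)/\Oc)$. The $\eta_j$ are independent on $2S'_E$, because they are independent on $2S_0$. Hence $\mathbb S'$ is smooth of dimension $2\sigma-c=h^0(2S_0)-1$ at our $E$-point.

The component of $\mathbb S'$ through this point is stable under scaling $p$. So the closure of its image in $C^{(\sigma)}$ is a $k$-variety of dimension at most $h^0(2S_0)-2$. This variety contains $S'_E$, and therefore also its reduction $S_0$. The lemma follows, since $S_0\le\overline S$.
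\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

\begin{proof}
Order the pairs $B_i$ with $i\notin J$. The sheaf $\Fc$ is a direct summand of the direct image of $\Sc_J$ from this finite cover. So $\Sc_J$ has a nonzero costalk at some point over $y$. At that point the ordered zeros add up to $D-2\sum_{i\in J}P_i$.

For each point of $D$ other than the $P_i$ with $i\in J$, forget one of the ordered zeros lying there. The forgotten zeros are distinct, so the forgetful map is \'etale at our point. Its target is the scheme $Z$ of Lemma~\ref{lem:mark} for the family $T=\operatorname{Spec}\Omega$, $R=0$, $\Vc=V$, with $I=J$. The remaining ordered zeros add up to $D-D_{\mathrm{red}}-\sum_{i\in J}P_i$.

Lemma~\ref{lem:mark} now produces a linear family with a critical point, and we apply Lemma~\ref{lem:approx} to it. We obtain a relative divisor $R_\gamma$ on $C_O$ and points $x_i$, $i\in J$, such that \eqref{eq:star} holds with $\Vc_\gamma=H^0(C_O,K(-R_\gamma))$. The divisor $S=R_\gamma+\sum_{i\in J}x_i$ reduces to $D-D_{\mathrm{red}}$.

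For $i\in J$, let $e_i\in H^0(K|_S)$ be the element given by a local generator of $K(-S+x_i)$ at $P_i$, and by zero elsewhere. By \eqref{eq:star}, $e_i$ is not in the image of $V_O$. The module $E/\pi O$ is an injective cogenerator. So for each $i$, some $O$-linear map $H^0(K|_S)\to E/\pi O$ kills the image of $V_O$ but not $e_i$. A general $\Omega$-linear combination $\varphi$ of these maps kills none of the $e_i$.

The set $\Pi$ attached to $\varphi$ contains $P_i$ for all $i\in J$, so $\operatorname{trdeg}_kk(\Pi)\ge|J|$. Lemma~\ref{lem:hensel} finishes the proof.
\end{proof}

\section{Stable cohomology of ordered canonical divisors}\label{sec:coho}

We begin with Petri curves. The argument uses Artin's theorem in the same way as the general case, and there are no singularities to deal with.

\subsection{Proof of Theorem~\ref{thm:petri}}

\begin{proof}
The scheme $I_e$ is a fibre of $C^{(e)}\times C^{(N-e)}\to\Pic^N(C)$. At $(D,D')\in I_e$, the cokernel of the differential of this map is dual to
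\[
H^0(K-\operatorname{lcm}(D,D'))\cong H^0(G),\qquad G=\gcd(D,D').
\]
There is a nonzero $\tau\in H^0(K-2G)$. If $s_0,s_1\in H^0(G)$ were independent, then $s_0\otimes\tau s_1-s_1\otimes\tau s_0$ would violate the Petri condition. So $h^0(G)=1$, and the tangent space of $I_e$ has dimension $N-g+1=r$. Since $I_e$ has pure dimension $r$, it is smooth.

Fix a point $P\in C$, and for $n\ge0$ put
\[
I^{n}:=\{(D,D')\in C^{(e)}\times C^{(N-e+n)}: D+D'\sim K+nP\}.
\]
Adding $P$ to $D'$ embeds $I^{n-1}$ in $I^{n}$. The complement $U$ is proper over the affine variety $(C\setminus P)^{(N-e+n)}$, with fibres of dimension at most $t(e)$. It is locally cut out by $g$ equations in a smooth variety of dimension $N+n$. The Verdier duals of Lemma~\ref{lem:perv}(1) and (2) therefore give $H^i_c(U)=0$ for $i<N+n-g-t(e)$.

It follows that $H^i(I^n)\to H^i(I^0)=H^i(I_e)$ is an isomorphism for all $n$ and all $i<r-1-t(e)$. For large $n$, the variety $I^n$ is the projectivization of a vector bundle of large rank on $C^{(e)}$. The projective bundle formula concludes the proof.
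\end{proof}

\subsection{Proof of Main Theorem~\ref{thm:main}}

For a nonzero differential $\omega$ with divisor $D$, put $\nu(\omega)=\deg(D-D_{\mathrm{red}})$.

\begin{lem}\label{lem:dim}
If $t(2m)\le h$, then the closed set $\Sigma=\{[\omega]\in|K|:\nu(\omega)\ge m\}$ has dimension at most $r-m+h$. Over $\Omega$, the subset on which $\omega$ vanishes at $n$ given points among the $P_i$ has dimension at most $r-m+h-n$.
\end{lem}

\begin{proof}
If $\nu(\omega)\ge m$, then $\dv\omega$ contains a divisor $G=\sum_{a=1}^\mu n_ax_a$ with $n_a\ge2$ and $\sum(n_a-1)=m$. Its degree is $m+\mu\le2m$. Such divisors depend on $\mu$ parameters, and
\[
\dim|K-G|=r-\deg G+h^0(G)-1\le r-m-\mu+h.
\]
This proves the first claim. The variety of elements of $\Sigma$ with $n$ chosen zeros is finite over $\Sigma$. The second claim follows by taking its generic fibre over $C^n$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
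We extend scalars to $\Omega$, which does not change cohomology, and use the notation of Section~\ref{sec:local}. Suppose that a Young diagram has second row of length at least $m$. Choose a tableau whose $i$-th column contains $2i-1$ and $2i$ for each $i\le m$. Its polytabloid is a nonzero vector on which each transposition $(2i-1\ \,2i)$, $i\le m$, acts by $-1$. The subspace of all such vectors in $H^n(X)$ is $H^n(Y,\Fc)$. So it suffices to show that
\begin{equation}\label{eq:goal}
H^n(Y,\Fc)=0\qquad\text{for } n>2r-m+2h.
\end{equation}

We partition $Y$ as follows. For $i=1,2,\dots,m$ in turn, record the multiplicity $a_i\in\{0,1,2\}$ of $P_i$ in $B_i$. Stop as soon as the value $2$ has been recorded $h$ times. The points with a given record form a locally closed subset $\iota\colon Y_a\to Y$.

Each step refines the previous partition by the closed conditions $a_i\ge1$ and $a_i\ge2$. By the localization triangles, $R\Gamma(Y,\Fc)$ is an iterated extension of the complexes $R\Gamma(Y_a,\iota^!\Fc)$. Suppose that the record $a$ contains $n_1$ ones and $n_2$ twos. Then $Y_a$ is locally cut out by $n_1+2n_2$ equations. Since $\dim Y=r$, Lemma~\ref{lem:perv}(1) gives
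\[
\iota^!\Fc\in\pD^{\le r+n_1+2n_2}(Y_a).
\]
There are two kinds of records.

\begin{enumerate}
\item \textit{Records with $n_2<h$.} All $m$ values were recorded, and $n_1+2n_2\le m+h-1$. The stratum $Y_a$ is proper over the affine variety $\prod_i(C\setminus P_i)^{(2-a_i)}$. Each fibre is finite over a linear system $|K-\sum B_i|$, which has dimension at most $r-2m+h$. By Lemma~\ref{lem:perv}(2), $H^n(Y_a,\iota^!\Fc)$ vanishes for
\[
n>(r+m+h-1)+(r-2m+h)=2r-m+2h-1.
\]

\item \textit{Records with $n_2=h$.} Let $y\in Y_a$ be a closed point with $\nu(\omega)\le m$. Then $h^0(2(D-D_{\mathrm{red}}))-2\le h-1$. By Proposition~\ref{prop:local}, the costalk of $\Fc$ at $y$ vanishes. Hence $\iota^!\Fc$ is supported over $\Sigma$. On $Y_a$ the differential vanishes at $n_1+h$ of the points $P_i$. So Lemma~\ref{lem:dim} bounds the dimension of the support by $r-m-n_1$. By Lemma~\ref{lem:perv}(3), $H^n(Y_a,\iota^!\Fc)$ vanishes for
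\[
n>(r+n_1+2h)+(r-m-n_1)=2r-m+2h.
\]
\end{enumerate}
This proves \eqref{eq:goal}, and with it the theorem.
\end{proof}

\section{Arithmetic of rational functions of small degree}\label{sec:count}

We return to a curve $C$ over $\Fb_q$. We first estimate the number of functions over $\Fb_Q$, for $Q=q^j\to\infty$, with constants that may depend on $C$ and $d$. Lemma~\ref{lem:power} and a bound on Betti numbers then give uniform estimates over $\Fb_q$ itself.

\subsection*{Betti numbers of the space of rational functions}

\begin{prop}\label{prop:betti}
We have $\sum_i\dim H^i_c(\Hom_d(C,\Pb^1))\le6\cdot4^{6g+10d}$.
\end{prop}

\begin{proof}
Work over $\overline{\Fb}_q$ and fix $P\in C$. Let $H\subset\Hom_d(C,\Pb^1)$ be the subscheme of maps with $f(P)=(1:0)$. Using automorphisms of $\Pb^1$, we see that its complement is isomorphic to $\Ab^1\times H$. So it suffices to prove half of the stated bound for $H$.

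Put $n=2g+2d$ and $\mathcal L_i=H^0(\Oc(iP))$, and choose $b_0\in\mathcal L_n\setminus\mathcal L_{n-1}$. Let
\[
W:=\{(a,b,c)\in\mathcal L_{n-1}\times(b_0+\mathcal L_{n-1})\times\mathcal L_{n-1}:\ a(1-a)=bc\}.
\]
There are $3(g+2d)$ variables. The equation takes values in $\mathcal L_{2n-1}$, so it amounts to $3g+4d$ equations of degree at most $2$. By Theorem~\ref{thm:katz}, the Betti numbers of $W$ with compact support add up to at most $3\cdot4^{6g+10d}$.

For a point of $W$, consider the map
\[
\Phi=\begin{pmatrix}a&b\\c&1-a\end{pmatrix}\colon\ \Oc^2\to\Oc(nP)^2.
\]
Its determinant is zero. It vanishes nowhere, since its trace is $1$ and $b$ generates $\Oc(nP)$ at $P$. So its image is a line subbundle, and this defines a map $f\colon C\to\Pb^1$ with $f(P)=(1:0)$. The degree of $f$ is locally constant on $W$. Let $W_d$ be the open and closed subset on which it equals $d$.

Let $f=(s_0:s_1)\in H$, where $s_0,s_1$ generate a line bundle $A$ of degree $d$. The points of $W_d$ over $f$ are the matrices $(s_iu_j)$, where $u_0,u_1\in H^0(A^{-1}(nP))$ satisfy $s_0u_0+s_1u_1=1$ and $u_1(P)$ has the value prescribed by $b_0$. The conditions on $a$ and $c$ are automatic, because $s_1(P)=0$ forces $u_0(P)=0$.

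The bundle $A^{-2}((n-1)P)$ has degree $2g-1$, so its $H^1$ vanishes. By the Koszul complex of $(s_0,s_1)$, the solutions form a torsor under its $g$-dimensional space of sections. The same holds in families, by cohomology and base change. So $W_d\to H$ is an affine space bundle, and $H^*_c(W_d)$ is a shift and twist of $H^*_c(H)$.
\end{proof}

\subsection*{Removing base points}

Over $\Fb_Q$, write the zeta function of $C$ as
\[
Z(u)=\sum_{e\ge0}A_eu^e=\frac{L(u)}{(1-u)(1-Qu)},\qquad A_e=\#C^{(e)}(\Fb_Q).
\]
The $2g$ inverse roots of $L$ have absolute value $Q^{1/2}$. Let $F_e(Q)$ be the number of functions of degree $e$, with $F_0(Q)=Q$, and put $F(u)=\sum F_e(Q)u^e$. We write $\#I_e$ for $\#I_e(\Fb_Q)$, which is zero unless $0\le e\le N$.

We count the pairs consisting of an effective divisor $D$ of degree $e$ and a function $f\in H^0(\Oc(D))$. Sorting them by the polar divisor of $f$ gives the coefficient of $u^e$ in $F(u)Z(u)$. On the other hand, Riemann--Roch gives
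\[
Q^{h^0(D)}=Q^{e+1-g}\big(1+(Q-1)\,\#|K-D|(\Fb_Q)\big).
\]
Therefore
\begin{equation}\label{eq:sieve}
F(u)=Q^{1-g}\,\frac{Z(Qu)}{Z(u)}+\frac{Q^{1-g}(Q-1)}{Z(u)}\sum_{e\ge0}\#I_e\,(Qu)^e.
\end{equation}
Let $M'_d(Q)$ be the coefficient of $u^d$ in the first term.

\begin{lem}\label{lem:uniform}
Suppose that $F_d(Q)-M'_d(Q)=O(Q^\lambda)$ as $Q=q^j\to\infty$, where $\lambda\ge\frac{3d}2+1-g$. Then $|F_d-M_d|\le8\cdot4^{6g+10d}q^\lambda$.
\end{lem}

\begin{proof}
Put $c(u)=(1-u)L(Qu)/L(u)=\sum c_iu^i$, so that $Z(Qu)/Z(u)=c(u)/(1-Q^2u)$. Then
\[
M'_d(Q)=Q^{2d+1-g}\sum_{i\le d}c_iQ^{-2i}.
\]
For $Q=q$, the identity $L(1/q)=q^{-g}\#\Pic^0(C)(\Fb_q)$ gives
\begin{equation}\label{eq:main}
M_d=q^{2d+1-g}\,c(q^{-2}).
\end{equation}

Define $\gamma_i$ by $\sum\gamma_ix^i=\big(\frac{1+x}{1-x}\big)^{2g+1}$, and note that $\sum\gamma_i2^{-i/2}\le6^{2g+1}$. As a function of $j$, the coefficient $c_i$ is a power sum with at most $\gamma_i$ terms, each of absolute value at most $Q^{3i/2}$. Hence $M'_d(Q)$ is a power sum with at most $2^{d/2}6^{2g+1}\le4^{6g+10d}$ terms. Likewise,
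\[
|M_d-M'_d(q)|\le q^{2d+1-g}\sum_{i>d}\gamma_iq^{-i/2}\le2^{d/2}\,6^{2g+1}\,q^{3d/2+1-g}\le4^{6g+10d}q^\lambda.
\]

By the Grothendieck trace formula and Proposition~\ref{prop:betti}, $F_d(Q)$ is a power sum with at most $6\cdot4^{6g+10d}$ terms. Lemma~\ref{lem:power} therefore gives $|F_d-M'_d(q)|\le7\cdot4^{6g+10d}q^\lambda$.
\end{proof}

\subsection*{Proofs of the counting theorems}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The hypothesis on $d$ implies $2m\le N$. Put $\Delta_e=\#I_e-\#I_{e-1}$. The cohomology of $I_e$ is the part of $H^*(X)$ fixed by $S_e\times S_{N-e}$. By Young's rule, the representation of $S_N$ on subsets of size $e$ is the sum of the irreducible representations $(N-b,b)$ with $0\le b\le\min(e,N-e)$.

So, up to sign, $\Delta_e$ is the alternating trace of Frobenius on the multiplicity space of $(N-b,b)$ in $H^*(X)$, where $b=\min(e,N+1-e)$. For $e\le d$ we have $b\ge\min(e,m)$.

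For $1\le e\le d$, apply Main Theorem~\ref{thm:main} with $\min(e,m)$ in place of $m$. It shows that the multiplicity space lives in degrees at most $2r-\min(e,m)+2h$. Since $X$ is proper, the eigenvalues of $\Frob_Q$ on $H^n(X)$ have absolute value at most $Q^{n/2}$ \cite{Del}. Hence
\[
\Delta_e=O\big(Q^{\,r-\min(e,m)/2+h}\big)\qquad(0\le e\le d),
\]
the case $e=0$ being clear.

The second term of \eqref{eq:sieve} equals
\[
Q^{1-g}(Q-1)\,\frac{1-u}{L(u)}\sum_{e\ge0}\Delta_e\,(Qu)^e,
\]
and the coefficient of $u^i$ in $(1-u)/L(u)$ is $O(Q^{i/2})$. So $\Delta_e$ contributes
\[
O\big(Q^{\,1+h+(d+e-\min(e,m))/2}\big)
\]
to the coefficient of $u^d$. Since $m\le d$, we have $e-\min(e,m)\le d-m$. Thus $F_d(Q)-M'_d(Q)=O(Q^\lambda)$ with $\lambda=d+1-m/2+h$. Finally $\lambda\ge\frac{3d}2+1-g$, because $d\le2g-m$. Lemma~\ref{lem:uniform} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:petricount}]
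Let $e\le d$ and $t=t(d)$, and take $Q$ so large that $C(\Fb_Q)$ is nonempty. The variety $I_e$ is smooth and projective, so Poincar\'e duality gives
\[
\#I_e=Q^r\sum_i(-1)^i\tr\big(\Frob_Q^{-1}\mid H^i(I_e)\big).
\]
By purity, the terms with $i\ge r-1-t$ contribute $O(Q^{(g+t)/2})$. The same is true with the graded space $\bigoplus_aH^{*-2a}(C^{(e)})(-a)$ in place of $H^*(I_e)$. For that space the whole expression equals $Q^{r-e}A_e/(1-Q^{-1})$. So Theorem~\ref{thm:petri} yields
\[
(Q-1)\,\#I_e=Q^{g-e}A_e+O\big(Q^{1+(g+t)/2}\big).
\]

Insert this in \eqref{eq:sieve}. Modulo $u^{d+1}$, the terms $Q^{g-e}A_e$ contribute only the constant $Q$. The coefficient of $u^i$ in $1/Z(u)$ is $O(Q^i)$. Hence $F_d(Q)-M'_d(Q)=O(Q^\lambda)$ with $\lambda=d+2-(g-t)/2$. Since $d\le g$, Lemma~\ref{lem:uniform} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In each case we have $|F_d-M_d|\le2^{32g+3}q^{d+1-\sigma}$, with $\sigma$ as follows.
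\begin{enumerate}[(i)]
\item By Lemma~\ref{lem:cast}, Theorem~\ref{thm:count} applies with $m=7w$ and $h=2w$. So $\sigma=3w/2\ge g/28-3/2$.
\item Theorem~\ref{thm:count} applies with $m=\lfloor g/2\rfloor$ and $h=\max(1,t(g))$. So $\sigma\ge g/4-\varepsilon g/8-5/4$.
\item On a Petri curve $h^0(A)h^1(A)\le g$ for all $A$, which gives $t(g)\le\sqrt g$. By Theorem~\ref{thm:petricount}, $\sigma\ge g/2-\sqrt g/2-1$.
\end{enumerate}
Thus $\sigma\ge(1-\theta-\varepsilon/4)g$ once $g$ is large in terms of $\varepsilon$. As $q\ge16$, formula \eqref{eq:main} gives
\[
M_d\ge q^{2d+1-g}\,(1-q^{-2})\Big(\frac{1-q^{-1/2}}{1+q^{-3/2}}\Big)^{2g}\ge2^{-g}q^{2d+1-g}.
\]
So the relative error is at most $2^{34g}q^{g-d-\sigma}\le2^{34g}q^{-3\varepsilon g/4}$. This is at most $q^{-\varepsilon g/2}$ when $q\ge2^{136/\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irred}]
Theorem~\ref{thm:count} over $\Fb_Q$ gives $F_d(Q)\sim Q^{2d+1-g}$ as $Q\to\infty$. By the Lang--Weil estimate, $\Hom_d(C,\Pb^1)$ has dimension $2d+1-g$ and has exactly one geometric component of that dimension. Every component has dimension at least $\chi(f^*T_{\Pb^1})=2d+1-g$ by \cite[Theorem II.1.2]{Kol}. So there are no other components.
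\end{proof}

\end{document}
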